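# The Borel transform of a holonomic $\mathcal D$-module and the Stokes data of Laplace transforms in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that each level of the Stokes phenomenon of an arbitrary holonomic $\mathcal D$-module, in any dimension, is governed by an ordinary perverse sheaf. Direct images of $\mathcal D$-modules become direct images of these perverse sheaves, and the Laplace transformation in $n$ variables becomes the Radon transformation.

## 1. Introduction

### 1.1. Stokes data and integral transformations

For a regular holonomic module on the affine line, the Stokes matrices of the Laplace transform can be read off from the associated perverse sheaf [Mal91, Chap. XII], [DHMS20]. For irregular modules, Hien and Sabbah [HS15] defined a topological local Laplace transformation. They computed it for an elementary connection whose ramification order and pole order are coprime. Mochizuki [Moc18] then treated all holonomic modules on the line, and Douçot and Hohl [DH26] obtained closed formulas for symmetric irregular classes.

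Much less is known in higher dimension. The Riemann–Hilbert functor of D'Agnolo and Kashiwara [DK16] is compatible with direct images and with the Laplace transformation [KS16]. However, its values are $\mathbb R$-constructible ind-sheaves, to which Picard–Lefschetz theory does not directly apply. The explicit results we know of concern regular modules and their exponential twists. See [IT18], [Tak22], [KT24] for exponential factors and monodromies of Laplace transforms, and [Rou06], [Hei15] for direct images from a surface.

We prove that the description by a perverse sheaf, familiar from the regular case in one variable, holds for every holonomic module, in every dimension and at every level. We then use it to describe the Stokes data of direct images and of Laplace transforms.

### 1.2. Stokes structures of level $q$

Varieties are smooth and quasi-projective over $\mathbb C$, and sheaves are taken in the analytic topology. We write $E^g$ for the rank one connection $d+dg$. The functor $\mathrm{DR}$ is normalized to send holonomic modules to perverse sheaves. Modules on $Z\times\mathbb A^1_t$ are holonomic and localized along $t=0$, and their pull-backs by projections keep the same name. We fix an integer $q\geq1$.

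Let $N$ be a germ of meromorphic connection at $t=0$, and let $L$ be its local system of horizontal sections on the circle $S^1$ of arguments $\theta$. Locally $L=\bigoplus L_\varphi$, where the sections of $L_\varphi$ behave like $e^\varphi$. The $\varphi$ are the *exponential factors* of $N$.

Let $L^+$ (resp. $L^-$) consist of the sections which are $O(e^{C|t|^{-q}})$ for some (resp. every) real $C$. Then $G=L^+/L^-$ is a local system. Locally it is the sum of the $L_\varphi$ with
$$\varphi=ct^{-q}+(\text{terms of smaller pole order}),\qquad c\in\mathbb C .$$
For $s\in\mathbb C$, let $G_{<s,\theta}\subset G_\theta$ be the sum of those with $\operatorname{Re}((c-s)e^{-iq\theta})<0$. We call $(G,G_{<\bullet})$ the *Stokes structure of level $q$* of $N$.

The summands with a given $c$ form a local system $\operatorname{gr}_cG$, which inherits a Stokes filtration of levels $<q$. After a ramification of $t$, the Stokes matrices of $N$ factor into those of the level $q$ structures of the connections $N\otimes E^{a(t)}$, as $q$ and $a$ vary.

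A point $z\in Z$ is *good* for a module $M$ on $Z\times\mathbb A^1_t$ if, near $(z,0)$, $M$ is a meromorphic flat bundle with poles only on $t=0$ and with a good formal structure. Good points contain a Zariski dense open set. We denote by $M_z$ the restriction of $M$ to $\{z\}\times\mathbb A^1$.

### 1.3. Statement of the results

Let $s$ be a new variable. The *Borel transform* of $M$ at level $q$ is the complex
$$B(M):=\mathrm{DR}\bigl(M\otimes E^{s/t^q}\bigr)\big|_{t=0}\quad\text{on }Z\times\mathbb C_s .$$

For $\vartheta\in S^1$ and $s\in\mathbb C$, consider the closed half-plane
$$H_{\vartheta,s}=\{s'\in\mathbb C\mid \operatorname{Re}((s'-s)e^{-i\vartheta})\geq0\}.$$
For a complex $P$ on $Z\times\mathbb C$, let $\mathcal F(P)$ be its integral with compact supports over this family of half-planes. It is a complex on $Z\times S^1\times\mathbb C$ with stalks $R\Gamma_c(\{z\}\times H_{\vartheta,s},P)$. Set $[q](z,\theta,s)=(z,q\theta,s)$.

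**Theorem 1.1.** *Let $M$ be any holonomic module on $Z\times\mathbb A^1$.*

1. *$B(M)$ is a perverse sheaf. The functor $B$ is exact and commutes with direct images by proper maps $Z\to Z'$.*
2. *There is a complex $\mathrm{St}(M)$ on $Z\times S^1\times\mathbb C$, which commutes with the same direct images, and a functorial isomorphism*
$$\mathcal F(B(M))\simeq[q]_*\mathrm{St}(M).$$
3. *At a good point $z$, the restriction of $\mathrm{St}(M)[-\dim Z]$ to $\{z\}\times S^1\times \mathbb C$ is the sheaf with stalks $G_\theta/G_{<s,\theta}$, where $G$ is the Stokes structure of level $q$ of $M_z$.*

Propositions 2.1 and 3.1 express $B(M)$ and $\mathrm{St}(M)$ in terms of Stokes filtrations on a resolution, turning points included.

**Theorem 1.2 (Direct images).** *Assume that $Z$ is projective, let $\pi$ denote projection along $Z$, and let $M$ be a holonomic complex on $Z\times\mathbb A^1$. Let $G^k$ be the Stokes structure of level $q$ of $\mathcal H^k\pi_+M$. Then*
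$$\bigoplus_{q\theta=\vartheta}G^k_\theta/G^k_{<s,\theta}\;\simeq\;H^k_c\bigl(Z\times H_{\vartheta,s},\,B(M)\bigr)$$
*as sheaves in $(\vartheta,s)$. The summand indexed by $\theta$ is $H^k(Z,\mathrm{St}(M)|_{\theta,s})$.*

This covers the direct image by any function $f:X\to\mathbb A^1$, proper or not: embed $X$ in $\overline X\times\mathbb A^1$ by the graph of $f$.

The right-hand side is the half-plane filtration of the perverse sheaf $P={}^p\mathcal H^kR\pi_*B(M)$ on $\mathbb C$. The same filtration describes the Laplace transform of the *regular* module attached to $P$ [Mal91], [KKP08, §2.3]. Its graded pieces are the vanishing cycles of $P$. The off-diagonal blocks of its Stokes matrices are, up to sign, the maps from one space of vanishing cycles to another through the nearby cycles [DHMS20]. In this sense every Stokes multiplier of every direct image is a Picard–Lefschetz map.

Now let $V=\mathbb A^n_x$, with dual space $V^*=\mathbb A^n_y$, and let $\pi$ denote projection along $V$. For $M$ on $V\times\mathbb A^1$ and $P$ on $V\times\mathbb C$, set
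$$\widehat M=\pi_+\bigl(M\otimes E^{-\langle x,y\rangle/t^q}\bigr),\qquad \operatorname{Rad}P=R\pi_!\,\alpha^{-1}P[n],$$
where $\alpha(x,y,s)=(x,s-\langle x,y\rangle)$. The Radon transform $\operatorname{Rad}P$ integrates $P$ over the non-vertical hyperplanes of $V\times\mathbb C$. We use the same formula with $\theta$ as a parameter.

**Theorem 1.3 (Laplace transformation).** *For every holonomic $M$, there is a functorial morphism $\operatorname{Rad}B(M)\to B(\widehat M)$ whose cone is a pull-back from $V^*$. Moreover*
$$\mathrm{St}(\widehat M)\simeq\operatorname{Rad}\,\mathrm{St}(M).$$
*In particular, if $y$ is good for $\widehat M$ and $\widehat G$ is the Stokes structure of level $q$ of $\widehat M_y$, then*
$$\bigoplus_{q\theta=\vartheta}\widehat G_\theta/\widehat G_{<s,\theta}\;\simeq\;H^0_c\bigl(\{(x,s')\mid s'+\langle x,y\rangle\in H_{\vartheta,s}\},\,B(M)\bigr).$$

No tameness at infinity is assumed. To treat the usual Laplace transform $\widehat M_0$ of a module $M_0$ on $V$, choose $b\in\mathbb Z^n$ and let $M$ be the pull-back of $M_0$ by $x_i\mapsto t^{b_i-q}x_i$. Then $\widehat M$ is the pull-back of $\widehat M_0$ by $y_i\mapsto t^{-b_i}y_i$. Twisting $M$ by $E^{a(t)-\langle x,\eta(t)\rangle}$ gives access to other exponential factors and other arcs.

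The last result identifies the Stokes filtrations on the graded pieces of $\widehat G$. Replacing $t$ by a root, and $q$ by the corresponding multiple, we assume that the exponential factors of $M$ and $\widehat M$ at good points are unramified.

Let $y_0$ be good for $\widehat M$, and let $c(y)$ be the coefficient of $t^{-q}$ in an exponential factor of order $\leq q$. For a holomorphic germ $A(y,t)$ with $A(y,0)=c(y)$, let $F_A\subset\operatorname{gr}_c\widehat G_\theta$ be spanned by the $L_\varphi$ such that $e^{\varphi-A/t^q}$ has moderate growth near $(y_0,\theta)$. These subspaces form the Stokes filtration of $\operatorname{gr}_c\widehat G$.

**Theorem 1.4 (Lower levels).** *Set $x_0=dc(y_0)\in V$.*

1. *The filtered local system $(\operatorname{gr}_c\widehat G,F_\bullet)$ depends only on the analytic germ of $M$ at $(x_0,0)$.*
2. *Assume that the Hessian of $c$ is invertible at $y_0$ and that $x_0$ is good for $M$. Let $A^*(x,t)$ be the critical value of $y\mapsto A(y,t)-\langle x,y\rangle$, set $c^*=A^*|_{t=0}$, and let $G$ be the Stokes structure of level $q$ of $M_{x_0}$. There is a canonical isomorphism*
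$$\operatorname{gr}_c\widehat G\simeq\operatorname{gr}_{c^*}G\otimes\mathbb L,$$
*where $\mathbb L$ has rank one and monodromy $(-1)^{nq}$. For every $A$, it carries $F_A$ onto $F_{A^*}\otimes\mathbb L$.*

Thus the Laplace transformation acts at the level of its kernel by a Radon transformation. At non-degenerate stationary points it leaves all lower levels unchanged, apart from the twist by $\mathbb L$ and the Legendre transformation of the indices.

**Remarks 1.5.**

1. The perverse sheaf alone determines $[q]_*G$, hence the direct sum of the $q$ rotations of $G$. The splitting into $q$ summands is carried by $\mathrm{St}(M)$. The attachment of consecutive levels is also additional information, given by Theorem 1.4 and Remark 5.2.
2. In dimension one and for exponential type, $B$ is the functor used in [KKP08]. The relation between $\mathrm{DR}(R\otimes E^{1/f})$ and nearby cycles, for $R$ regular, is due to Sabbah [Sab96]. The complex $\mathcal L$ below is, up to a shift, that of moderate nearby cycles studied in [Sab26].
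3. The link between Fourier and Radon transformations goes back to Brylinski [Bry86]. Our treatment of the hyperplane at infinity is modelled on the proof that the Fourier transformations with and without supports agree [KL85].

Section 2 computes a moderate de Rham complex with parameter $s$. Theorems 1.1 and 1.2 are proved in Section 3. Section 4 proves Theorem 1.3 and applies it to elementary connections in $n$ variables. Section 5 proves Theorem 1.4.

## 2. Moderate de Rham complexes over the Borel plane

### 2.1. Reminder on moderate de Rham complexes

Let $D$ be a simple normal crossing divisor in a complex manifold $Y$. Let $\varpi:\widetilde Y\to Y$ be the real blow-up of its components, and let $\mathcal A$ be the sheaf on $\widetilde Y$ of holomorphic functions with moderate growth. We write $\mathrm{DR}^{\rm mod}$ for the de Rham complex with coefficients in $\mathcal A$. On a product with the $t$-line, the divisor is always $t=0$. We use the following facts.

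**(a)** The sheaf $\mathcal A$ is flat over $\mathcal O_Y$, and $R\varpi_*\mathcal A=\mathcal O_Y(*D)$ [Moc14, Chap. 4], [Sab26, §3]. Hence $\mathrm{DR}^{\rm mod}$ is a triangulated functor and $R\varpi_*\mathrm{DR}^{\rm mod}N=\mathrm{DR}(N(*D))$.

**(b)** Let $e:Y\to Z\times\mathbb A^1$ be projective, with $(t\circ e)^{-1}(0)\subset D$, and let $N=N(*D)$ be holonomic. Then $R\tilde e_*\mathrm{DR}^{\rm mod}N\simeq\mathrm{DR}^{\rm mod}(e_+N)$. This also holds in the analytic category. See [Moc14, Th. 4.1.5 and Cor. 4.7.5] and [Sab13, Prop. 8.9]; it is used in this form in [HS15, §3].

**(c)** For a submersion $\gamma$ of relative dimension $d$ which preserves $t$, we have $\mathrm{DR}^{\rm mod}(\gamma^+N)\simeq\tilde\gamma^{-1}\mathrm{DR}^{\rm mod}(N)[d]$. This is the Poincaré lemma with parameters.

**(d)** Let $N$ be a good meromorphic flat bundle. Locally on $\widetilde Y$, $\mathcal A\otimes N$ is a direct sum of modules $\mathcal A\otimes E^{-\varphi}$. In local ramified coordinates, each $\varphi$ is zero or a unit divided by a nonconstant monomial. For any $\varphi$ of this form, $\mathrm{DR}^{\rm mod}(E^{-\varphi})$ has cohomology in its lowest degree only [Sab13, Chap. 12].

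**(e)** An algebraic meromorphic flat bundle becomes good after a projective modification [Ked11], [Moc11].

A complex on a product $W\times\mathbb C_s$ is *constant in $s$* if it is a pull-back from $W$. Equivalently, its cohomology sheaves are constant on each $\{w\}\times\mathbb C$ [KS90, Prop. 2.7.8]. This property is local on $W$ and is preserved by proper direct images in $W$.

### 2.2. The complex $\mathcal S(M)$

For $M$ on $Z\times\mathbb A^1$, we set
$$\mathcal L(M)=\mathrm{DR}^{\rm mod}(M)\big|_{Z\times S^1},\qquad \mathcal S(M)=\mathrm{DR}^{\rm mod}\bigl(M\otimes E^{s/t^q}\bigr)\big|_{Z\times S^1\times\mathbb C}.$$
By (b), both commute with proper direct images in $Z$. By (a),
$$R\varpi_*\mathcal S(M)=B(M).\tag{2.1}$$
If $A(z,t)$ is holomorphic, the change of variable $s\mapsto s+A(z,t)$ gives
$$\mathcal S(M\otimes E^{A/t^q})=\tau^{-1}\mathcal S(M),\qquad \tau(z,\theta,s)=(z,\theta,s+A(z,0)).\tag{2.2}$$

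We shall use the following homotopy twice. Let $\omega$ be a form with values in $M\otimes E^{s/t^q}$, and fix $s_1\in\mathbb C$. Integrating along a segment, put
$$K\omega=\int_{s_1}^s e^{(s'-s)/t^q}\,(\iota_{\partial_s}\omega)(s')\,ds'.$$
This is the usual Poincaré homotopy conjugated by $e^{s/t^q}$. Therefore
$$(\nabla K+K\nabla)\omega=\omega-e^{(s_1-s)/t^q}\,\omega|_{s=s_1}.\tag{2.3}$$
If $\omega$ has moderate growth, so does every term of (2.3) on the region $\operatorname{Re}((s-s_1)/t^q)\geq0$.

### 2.3. Computation on an adapted model

Let $e:Y\to Z\times\mathbb A^1$ and $D$ be as in (b), and put $h=t\circ e$. A meromorphic flat bundle $N$ on $(Y,D)$ is *adapted* if it is good near $h^{-1}(0)$ and if, for each exponential factor $\varphi$ at a point $y\in h^{-1}(0)$, either $g=h^q\varphi$ or $1/g$ is holomorphic in the local ramified coordinates. The value $g(y)\in\mathbb C\cup\{\infty\}$ is then defined.

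Let $\widetilde Y_0$ be the part of $\widetilde Y$ over $h=0$. It carries the function $\theta=\arg h$ and the local system $L$ of horizontal sections of $N$. We define subsheaves $L^+\subset L$ on $\widetilde Y_0$ and $L_<\subset L^+\boxtimes\mathbb C$ on $\widetilde Y_0\times\mathbb C$ by their stalks at $\tilde y$ and at $(\tilde y,s)$.

- If $g(y)=\infty$, the summand $L_\varphi$ lies in both stalks when $e^\varphi$ has moderate growth near $\tilde y$, and in neither otherwise.
- If $g(y)\neq\infty$, it lies in the stalk of $L^+$. It lies in that of $L_<$ if and only if $\operatorname{Re}((s-g(y))e^{-iq\theta})>0$.

The next proof identifies $L_<$ with a sheaf of horizontal sections of moderate growth. Hence $L_<$ does not depend on the local splitting, and neither does its union $L^+$ over all $s$.

**Proposition 2.1.** *If $N$ is adapted, then $\mathcal S(e_+N)\simeq R\tilde e_*L_<[\dim Y+1]$. Near a good point of a module $M$, we have $\mathcal S(M)\simeq L_<[\dim Z+2]$.*

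*Proof.* Near a good point, $M$ is adapted with $e=\mathrm{id}$. By (b) and (d), both assertions reduce to computing the stalk of $\mathrm{DR}^{\rm mod}(E^{s/h^q-\varphi})$ at a point $(\tilde y,s_0)$.

Suppose that $g(y)\neq s_0$. Write $\varphi-s/h^q$ as $\varphi\,(1-s/g)$ if $g(y)=\infty$, and as $(g-s)/h^q$ otherwise. In both cases it is a unit divided by a nonconstant monomial. By (d), the only cohomology is spanned by $e^{\varphi-s/h^q}$, when this function has moderate growth. That is the condition defining $L_<$.

Suppose that $g(y)=s_0$. We must show that the stalk is acyclic. Taking $s-g$ as a new variable, we may assume that $\varphi=0$ and $s_0=0$. Let $\omega$ be a closed germ, defined for $|s|<2\varepsilon$, and put $s_1=-\varepsilon e^{iq\theta(\tilde y)}$. Near $(\tilde y,0)$ we have $\operatorname{Re}((s-s_1)/h^q)\geq0$. By (2.3), with $h$ in place of $t$, the germ $\omega$ is cohomologous to $e^{(s_1-s)/h^q}\omega|_{s=s_1}$.

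The stalk of $\mathrm{DR}^{\rm mod}(E^{s_1/h^q})$ at $\tilde y$ is acyclic by (d), since $e^{-s_1/h^q}$ does not have moderate growth there. Thus $\omega|_{s=s_1}=\nabla\eta$ with $\eta$ of moderate growth. Then $e^{(s_1-s)/h^q}\eta$ is the required primitive. $\square$

**Lemma 2.2.** *The modules $e_+N$ with $N$ adapted generate the triangulated category of holonomic complexes on $Z\times\mathbb A^1$ localized along $t=0$.*

*Proof.* We argue by noetherian induction on the support of a module $M$. On some nonempty smooth affine open subset $U$ of the support, disjoint from $t=0$, the module $M$ comes from a flat bundle $N_U$. The cone of the morphism from $M$ to the direct image of $N_U$ has smaller support.

By resolution of singularities and (e), after shrinking $U$, this direct image is $e_+N$ with $N$ good. Each nonzero $h^q\varphi$ is a unit times a monomial with rational exponents. Only finitely many such monomials occur along the strata of $D$, and each defines a hyperplane in the corresponding cone. Choose a smooth projective toroidal modification whose fan refines these hyperplanes. On it, the exponents of each monomial have a common sign, so the pull-back of $N$ is adapted. $\square$

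## 3. The Borel transform

### 3.1. Perversity

*Proof of Theorem 1.1(1).* Put $N=M\otimes E^{s/t^q}$ and $T=\{t=0\}$. We first show that the natural morphism $N(!T)\to N=N(*T)$ is an isomorphism.

Let $N'$ be its image. It agrees with $N$ away from $T$. So for every local section $m$ of $M$, we have $t^km\otimes1\in N'$ for all large $k$. Since
$$\partial_s(t^km\otimes1)=t^{k-q}m\otimes1,$$
this holds for every $k\in\mathbb Z$. These sections generate $N$, so the morphism is surjective. Its dual is the corresponding morphism for $\mathbb DM\otimes E^{-s/t^q}$, which is surjective for the same reason. Hence it is an isomorphism, and $\mathbb DN=(\mathbb DN)(*T)$.

Mebkhout's positivity theorem [Meb04, Th. 3.5-2] states that, for a holonomic module localized along a hypersurface, the restriction of its perverse solution complex to that hypersurface is perverse. Applied to $\mathbb DN$, whose solution complex is $\mathrm{DR}(N)$, it shows that $B(M)$ is perverse.

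Since $B$ is triangulated, it is exact. It commutes with proper direct images by (2.1) and (b). $\square$

### 3.2. The inversion formula

For a complex $\mathcal K$ on $Z\times S^1\times\mathbb C$ or on $\widetilde Y_0\times\mathbb C$, define $I(\mathcal K)$ as follows. Pull $\mathcal K$ back by $(s,\zeta)\mapsto s+e^{iq\theta}\zeta$, where $\operatorname{Re}\zeta\geq0$, and take the direct image with proper supports along $\zeta$. Thus $I$ integrates over $H_{q\theta,s}$.

The functor $I$ commutes with restrictions and with direct images with proper supports in $Z$. It kills complexes that are constant in $s$, because a closed half-plane has no cohomology with compact supports. We set
$$\mathrm{St}(M):=I(\mathcal S(M)).$$

On an adapted model, put $Q=(L^+\boxtimes\mathbb C)/L_<$. Its stalk at $(\tilde y,s)$ is the sum of the $L_\varphi$ for which $g(y)$ is finite and belongs to $H_{q\theta,s}$.

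**Proposition 3.1.** *If $N$ is adapted, then $\mathrm{St}(e_+N)\simeq R\tilde e_*Q[\dim Y-1]$. Near a good point, $\mathrm{St}(M)\simeq Q[\dim Z]$.*

*Proof.* Since $I(L^+\boxtimes\mathbb C)=0$, we have $I(L_<)=I(Q)[-1]$.

On each $\{\tilde y\}\times\mathbb C$, the sheaf $Q$ is a sum of constant sheaves on closed half-planes of direction $q\theta+\pi$. Such a half-plane either misses $H_{q\theta,s}$, or meets it in a closed strip containing $\partial H_{q\theta,s}$. Restriction to $\operatorname{Re}\zeta=0$ is therefore an isomorphism on cohomology with compact supports.

The sheaf $Q$ is constant along the lines $\partial H_{q\theta,s}$, which are oriented by $\operatorname{Im}\zeta$. Hence $I(Q)=Q[-1]$, and we conclude by Proposition 2.1. $\square$

This proves Theorem 1.1(3).

**Lemma 3.2.** *For every holonomic complex $M$ and every $\vartheta\neq q\theta$,*
$$R\Gamma_c\bigl(\{(z,\theta)\}\times H_{\vartheta,s},\,\mathcal S(M)\bigr)=0.$$

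*Proof.* By Lemma 2.2, Proposition 2.1 and proper base change, it suffices to treat the restriction of $L_<$ to one plane $\{\tilde y\}\times\mathbb C$. This restriction is a sum of constant sheaves on $\mathbb C$ and of constant sheaves on open half-planes of direction $q\theta$, extended by zero.

The intersection of one of these sets with $H_{\vartheta,s}$ is empty, or a closed half-plane, or a sector containing exactly one of its sides, or a strip containing exactly one of its sides. Each nonempty one is homeomorphic to $[0,1)\times\mathbb R$, so its cohomology with compact supports vanishes. $\square$

*Proof of Theorem 1.1(2).* Integrate $\mathcal S(M)$ over the half-planes $H_{\vartheta,s}$, keeping $\theta$ and $\vartheta$ independent. This gives a complex $\mathcal T$ on $Z\times S^1_\theta\times S^1_\vartheta\times\mathbb C$. By (2.1), its direct image along $\theta$ is $\mathcal F(B(M))$.

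By Lemma 3.2, $\mathcal T$ is supported on $\vartheta=q\theta$. Its restriction to this set is $\mathrm{St}(M)$, by definition. Hence the direct image along $\theta$ is also $[q]_*\mathrm{St}(M)$. All these operations commute with proper direct images in $Z$. $\square$

### 3.3. Direct images

*Proof of Theorem 1.2.* When $Z$ is a point, that point is good for every module. By Theorem 1.1(3), the triangulated functor $\mathrm{St}$ then sends modules to sheaves, so it commutes with taking cohomology. For projective $Z$ we obtain
$$\mathrm{St}(\mathcal H^k\pi_+M)=\mathcal H^k\,\mathrm{St}(\pi_+M)=R^k\pi_*\mathrm{St}(M).$$
The left-hand side has stalks $G^k_\theta/G^k_{<s,\theta}$. It remains to apply $[q]_*$ and Theorem 1.1(2). $\square$

## 4. Laplace transformation and Radon transformation

### 4.1. The contribution of the hyperplane at infinity

*Proof of Theorem 1.3.* Let $\mathbb P^n=V\sqcup V_\infty$. Let $N$ be the extension of $M\otimes E^{-\langle x,y\rangle/t^q}$ to $\mathbb P^n\times V^*\times\mathbb A^1$ which is localized along $V_\infty$. By (b), $\mathcal S(\widehat M)=R\pi_*\mathcal S(N)$.

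Over $V$ we have $N\otimes E^{s/t^q}=\alpha^+(M\otimes E^{s/t^q})$. By (c), $\mathcal S(N)$ restricts there to $\alpha^{-1}\mathcal S(M)[n]$. We obtain a distinguished triangle
$$\operatorname{Rad}\mathcal S(M)\longrightarrow\mathcal S(\widehat M)\longrightarrow R\pi_*\bigl(\mathcal S(N)|_{V_\infty}\bigr)\xrightarrow{+1}.\tag{4.1}$$

We claim that the third term is constant in $s$. By symmetry it suffices to work in the chart $x_1=1/u$, $x_i=w_i/u$ for $i\geq2$. There,
$$s-\langle x,y\rangle=-\frac1u\Bigl(y_1-us+\sum_{i\geq2}w_iy_i\Bigr).$$
Replace the coordinate $y_1$ by $y_1'=y_1-us$. In the new coordinates, $N\otimes E^{s/t^q}$ is a pull-back by the projection forgetting $s$. By (c), so is $\mathcal S(N)$. Since $y_1'=y_1$ on $V_\infty=\{u=0\}$, the claim follows.

Applying $R\varpi_*$ to (4.1) gives the first assertion. The functor $I$ kills the third term. It commutes with $\operatorname{Rad}$, because $\alpha$ commutes with translations in $s$. This gives the second assertion. The final formula follows by applying $[q]_*$, taking stalks at $y$, and using parts (2) and (3) of Theorem 1.1. $\square$

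### 4.2. The case of an elementary connection in $n$ variables

Let $T=(\mathbb C^*)^n$, and let $p_i,k_i$ be positive integers. Let $\rho:T\to V$ be the map $u\mapsto(u_i^{p_i})$. Take $\varphi=u^{-k}\psi(u)$, with $\psi$ a polynomial and $\psi(0)\neq0$, and let $R$ be a regular flat bundle on $T$. We consider
$$M_0=\rho_+(E^{-\varphi}\otimes R),\qquad q=k_1+\dots+k_n .$$
Let $R_\theta$ be the pull-back of the local system of $R$ by $u\mapsto e^{i\theta}u$, and set
$$W_y(u)=\psi(0)u^{-k}+\sum_iy_iu_i^{p_i}.$$

**Corollary 4.1.** *For general $y$, the Stokes structure of level $q$ of $\widehat M_0$ along the arc $t\mapsto(t^{-p_i-q}y_i)_i$ is given by*
$$\widehat G_\theta/\widehat G_{<s,\theta}\simeq H^n_c\bigl(W_y^{-1}(H_{q\theta,s}),\,R_\theta\bigr).$$

*Proof.* The pull-back of $M_0$ by $x_i\mapsto t^{p_i}x_i$ is $e_+N$. Here $e=\rho\times\mathrm{id}$ is finite on $Y=\mathbb A^n_u\times\mathbb A^1_t$, and $N$ is the pull-back of $E^{-\varphi}\otimes R$ by $(u,t)\mapsto tu$.

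We have $g=u^{-k}\psi(tu)$, so $N$ is adapted. On $t=0$, the function $g$ is finite exactly on $T$, where it equals $\psi(0)u^{-k}$. Thus $Q$ is $R_\theta$ on the set $\{u\in T\mid\psi(0)u^{-k}\in H_{q\theta,s}\}$, extended by zero. Now apply Proposition 3.1 and Theorem 1.3. $\square$

For $n=1$ and $\varphi\in u^{-1}\mathbb C[u^{-1}]$, these are the elementary connections of [HS15], without the coprimality assumption. Lower levels then appear when $\gcd(p,q)>1$. By Theorem 1.4 their Stokes filtrations are split, since those of $M_0$ are.

## 5. The lower levels

In this section modules may be analytic, and $t$ varies in a small disc.

### 5.1. Vanishing cycles in the Borel plane

Let $j$ be the inclusion of $\Omega=\{\operatorname{Re}(se^{-iq\theta})>0\}$ in $Z\times S^1\times\mathbb C$. For a complex $\mathcal K$, set
$$\operatorname{van}\mathcal K=\operatorname{cone}\bigl(\mathcal K\to Rj_*j^{-1}\mathcal K\bigr)\big|_{s=0}.$$
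For $g$ holomorphic on $Z$, let $\mathbb C_g$ be the constant sheaf on $\{\operatorname{Re}((s-g)e^{-iq\theta})>0\}$, extended by zero.

**Lemma 5.1.** *If $\mathcal K$ is constant in $s$, then $\operatorname{van}\mathcal K=0$. The complex $\operatorname{van}\mathbb C_g$ vanishes wherever $g\neq0$, and it is the constant sheaf of rank one if $g\equiv0$.*

*Proof.* The first and last assertions hold because the fibres of $\Omega$ are open half-planes.

For the remaining one, put $f_1=\operatorname{Re}(se^{-iq\theta})$ and $f_2=\operatorname{Re}((s-g)e^{-iq\theta})$. The sheaf $\mathbb C_g$ is locally constant where $f_2\neq0$, so consider a point where $s=0$ and $f_2=0$. There $\partial_\theta f_1=0$, while $\partial_\theta f_2\neq0$ because $g\neq0$. Hence $f_1,f_2$ are part of a real coordinate system. In these coordinates both $\mathbb C_g$ and $Rj_*j^{-1}\mathbb C_g$ visibly have zero stalk. $\square$

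For a module $N$, put
$$\mathcal S^0(N)=\mathcal S(N)|_{s=0}[-1],\qquad\Phi(N)=\operatorname{van}\mathcal S(N)[-1].$$
Restriction of forms to $s=0$ defines a morphism $r$. Multiplication by $e^{-s/t^q}$, which has moderate growth along $\Omega$, defines a morphism $m$:
$$\mathcal S^0(N)\xrightarrow{\ r\ }\mathcal L(N)\xrightarrow{\ m\ }\bigl(Rj_*j^{-1}\mathcal S(N)\bigr)\big|_{s=0}[-1].$$
Let $\nu:\mathcal L(N)\to\Phi(N)$ be induced by $m$. By (2.3) with $s_1=0$, the composition $m\circ r$ is the adjunction morphism. Therefore
$$\nu\circ r=0.\tag{5.1}$$
These morphisms come from operations on the coefficient functions which involve only $s$ and $t$. They therefore commute with the isomorphisms (b) for projective maps in $Z$.

Let $z$ be a good point of $M$, and let $c$ be the coefficient of $t^{-q}$ in an exponential factor of order $\leq q$. By goodness, any other such coefficient is either identically $c$ or different from $c$ at $z$. Let $A|_{t=0}=c$. Then (2.2), Proposition 2.1 and Lemma 5.1 give
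$$\Phi(M\otimes E^{A/t^q})=\operatorname{gr}_cG\,[\dim Z+1]\quad\text{near }z.\tag{5.2}$$
In the lowest degree, $\nu$ sends a horizontal section $w$ of $M$, with $we^{-A/t^q}$ of moderate growth, to its class in $\operatorname{gr}_cG$. Hence *the image of $\nu$ is $F_A$*.

**Remark 5.2.** In the setting of Theorem 1.2, it follows that $\operatorname{gr}_cG^k=R^{k-1}\pi_*\Phi(M\otimes E^{c/t^q})$. The step $F_A$ of its Stokes filtration is the image of $R^{k-1}\pi_*\nu$, where $\nu$ is formed for $M\otimes E^{A/t^q}$. This attaches the lower levels of a direct image to the level $q$.

### 5.2. Localization at a stationary point

We say that $N$ is *non-stationary* at $z\in Z$ if there is a holomorphic germ $\gamma(z',t,s)=(\gamma_1(z',t,s),t)$ at $(z,0,0)$, together with an isomorphism $N\otimes E^{s/t^q}\simeq\gamma^+N$, both restricting to the identity on $s=0$.

At such a point, $(\gamma_1,t,s)$ is a coordinate system in which $\Omega$ has the same equation. By (c), $\mathcal S(N)$ is the pull-back of $\mathcal L(N)[1]$ in these coordinates. So $r$ is an isomorphism over $z$, and $\Phi(N)$ vanishes over $z$ by Lemma 5.1.

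**Lemma 5.3.** *Let $\pi:Z=\mathbb P^n\times U\to U$ be the projection, let $\sigma\in Z$ lie over $u\in U$, and put $k=-\dim U-1$. Assume that $N$ is non-stationary at every point of $\pi^{-1}(u)$ other than $\sigma$. Assume also that $\mathcal H^{k+1}\mathcal S^0(\pi_+N)$ vanishes over $u$. Then, for each $\theta$, restriction is an isomorphism*
$$\Phi(\pi_+N)_{u,\theta}\xrightarrow{\ \sim\ }\Phi(N)_{\sigma,\theta},$$
*and it identifies the images of $\mathcal H^k\nu$ on the two sides.*

*Proof.* Let $X=\pi^{-1}(u)\times\{\theta\}$. By (b), the stalks at $(u,\theta)$ of the complexes attached to $\pi_+N$ are the cohomology over $X$ of those attached to $N$. On $X$, both $\Phi(N)$ and the cone $\mathcal C$ of $r$ are supported at $\sigma$. This proves the first assertion.

Since $H^{k+1}(X,\mathcal S^0(N))=0$, the map
$$H^k(X,\mathcal L(N))\longrightarrow H^k(X,\mathcal C)=H^k(\mathcal C_{\sigma,\theta})$$
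is surjective. So every class in $H^k(\mathcal L(N)_{\sigma,\theta})$ is the sum of the restriction of a class on $X$ and of a class in the image of $r$. By (5.1), $\nu$ kills the latter. The two images are therefore equal. $\square$

**Lemma 5.4.** *Let $\beta(x,t)$ be a germ at $(x_0,0)\in\mathbb C^n\times\mathbb C$ such that $t^q\beta$ is holomorphic and vanishes on $t=0$. Put $v^2=v_1^2+\dots+v_n^2$ and $N=E^{\beta+v^2/t^q}$. Over the point $\sigma=(x_0,v=0)$, we have $\Phi(N)=\mathbb L[n+1]$, where $\mathbb L$ has rank one and monodromy $(-1)^{nq}$. At $(\sigma,\theta)$, the map $\mathcal H^{-n-1}\nu$ is onto if $e^{-\beta}$ has moderate growth near $(x_0,\theta)$, and it is zero otherwise.*

*Proof.* Let $v$ range over $\mathbb P^n$, with $N$ localized at infinity. The flow of $\frac1{2v_i}\partial_{v_i}$ at time $s$ adds $s$ to $v^2$. This vector field is holomorphic at the finite points where $v_i\neq0$. It is also holomorphic, and vanishes, on the part of the hyperplane at infinity where $1/v_i$ is a local equation. So $N$ is non-stationary away from $v=0$.

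The Gaussian integral gives $\pi_+N=E^\beta\otimes R$, with $R$ regular of rank one and monodromy $(-1)^{nq}$. By (2.2), $\mathcal S(\pi_+N)$ is locally $\mathbb C_g[n+2]$ with $g\equiv0$. In particular $\mathcal S^0(\pi_+N)=0$, and $\Phi(\pi_+N)[-n-1]$ is the local system of $R$. The map $\mathcal H^{-n-1}\nu$ for $\pi_+N$ is the inclusion of the horizontal sections of moderate growth. We conclude by Lemma 5.3. $\square$

### 5.3. End of the proof

*Proof of Theorem 1.4.* Let $U$ be a small neighbourhood of $y_0$. On $\mathbb P^n\times U$, consider
$$N_A=M\otimes E^{(A(y,t)-\langle x,y\rangle)/t^q},$$
localized along $V_\infty$. Its direct image is $\widehat M\otimes E^{A/t^q}$. Put $\sigma=(x_0,y_0)$.

We check that $N_A$ is non-stationary at the other points over $y_0$. It suffices to find a holomorphic $y'(x,y,t,s)$, equal to $y$ for $s=0$, such that
$$A(y',t)-\langle x,y'\rangle=A(y,t)-\langle x,y\rangle+s.$$
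At a finite point $x\neq x_0$, this follows from the implicit function theorem, since $dc(y_0)-x\neq0$. At infinity, use the chart of §4.1 and change only $y_1$. The equation becomes
$$uA(y',t)-y_1'=uA(y,t)-y_1+us,$$
and the implicit function theorem applies near $u=0$.

Since $y_0$ is good, Proposition 2.1 and (2.2) show that $\mathcal S^0(\pi_+N_A)$ is concentrated in degree $-n-1$. Lemma 5.3 and (5.2) now give an isomorphism of local systems on $S^1$,
$$\operatorname{gr}_c\widehat G\simeq\mathcal H^{-n-1}\Phi(N_A)\big|_{\{\sigma\}\times S^1},\tag{5.3}$$
under which $F_A$ is the image of $\nu$ at $\sigma$. The identifications (2.2) commute with $\pi$, so (5.3) does not depend on $A$. Its right-hand side and the maps $\nu$ at $\sigma$ involve only the germ of $M$ at $(x_0,0)$. This proves (1).

Under the assumptions of (2), the Morse lemma with parameters provides coordinates $(x,v,t)$ near $(\sigma,0)$ in which
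$$A(y,t)-\langle x,y\rangle=A^*(x,t)+v^2 .$$
Split $\mathcal A\otimes M$ near $(x_0,\theta)$ as in (d). This splits $\mathcal L(N_A)$, $\Phi(N_A)$ and $\nu$ into the contributions of the rank one modules
$$E^{\beta+v^2/t^q},\qquad\beta=A^*/t^q-\varphi .$$

If $\varphi$ has order $>q$, its summand in $\mathcal S(N_A)$ is constant in $s$. It contributes nothing to $\Phi$, by Lemma 5.1. Otherwise put $g=(t^q\varphi)|_{t=0}$. The summand is then a shift of $\mathbb C_{g-c^*-v^2}$, and it contributes nothing at $\sigma$ unless $g(x_0)=c^*(x_0)$.

Since $\operatorname{gr}_c\widehat G\neq0$, some $g$ satisfies this equality. By goodness of $x_0$, only one germ $g$ does. The same argument applies at every $y$ near $y_0$, and the points $dc(y)$ fill a neighbourhood of $x_0$. Hence this germ is $c^*$.

Lemma 5.4 applies to the summands with $g=c^*$. It identifies the right-hand side of (5.3), locally in $\theta$, with
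$$\Bigl(\bigoplus_{g=c^*}L_\varphi\Bigr)\otimes\mathbb L .$$
A change of splitting acts on this space through its block on the summands with $g=c^*$, which is also how it acts on $\operatorname{gr}_{c^*}G$. The local identifications therefore glue to an isomorphism $\operatorname{gr}_c\widehat G\simeq\operatorname{gr}_{c^*}G\otimes\mathbb L$.

Finally, by Lemma 5.4, the image of $\nu$ is the sum of the $L_\varphi\otimes\mathbb L$ for which $e^{\varphi-A^*/t^q}$ has moderate growth near $(x_0,\theta)$. This is $F_{A^*}\otimes\mathbb L$. $\square$

## References

[Bry86] J.-L. Brylinski, *Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques*, Astérisque 140–141 (1986).

[DHMS20] A. D'Agnolo, M. Hien, G. Morando, C. Sabbah, *Topological computation of some Stokes phenomena on the affine line*, Ann. Inst. Fourier 70 (2020).

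[DK16] A. D'Agnolo, M. Kashiwara, *Riemann–Hilbert correspondence for holonomic D-modules*, Publ. Math. IHÉS 123 (2016).

[DH26] J. Douçot, A. Hohl, *Combinatorics of the Fourier transform: Stokes data, Gale duality and frieze patterns*, arXiv:2608.17992.

[Hei15] H. Heizinger, *Stokes structure and direct image of irregular singular D-modules*, arXiv:1506.05959.

[HS15] M. Hien, C. Sabbah, *The local Laplace transform of an elementary irregular meromorphic connection*, Rend. Sem. Mat. Univ. Padova 134 (2015), arXiv:1405.5310.

[IT18] Y. Ito, K. Takeuchi, *On irregularities of Fourier transforms of regular holonomic D-modules*, arXiv:1801.07444.

[KS90] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[KS16] M. Kashiwara, P. Schapira, *Irregular holonomic kernels and Laplace transform*, Selecta Math. 22 (2016).

[KL85] N. Katz, G. Laumon, *Transformation de Fourier et majoration de sommes exponentielles*, Publ. Math. IHÉS 62 (1985).

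[KKP08] L. Katzarkov, M. Kontsevich, T. Pantev, *Hodge theoretic aspects of mirror symmetry*, Proc. Sympos. Pure Math. 78 (2008).

[Ked11] K. Kedlaya, *Good formal structures for flat meromorphic connections, II: excellent schemes*, J. Amer. Math. Soc. 24 (2011).

[KT24] K. Kudomi, K. Takeuchi, *On the monodromies at infinity of Fourier transforms of holonomic D-modules*, arXiv:2409.00423.

[Mal91] B. Malgrange, *Équations différentielles à coefficients polynomiaux*, Birkhäuser, 1991.

[Meb04] Z. Mebkhout, *Le théorème de positivité, le théorème de comparaison et le théorème d'existence de Riemann*, Sémin. Congr. 8, Soc. Math. France, 2004.

[Moc11] T. Mochizuki, *Wild harmonic bundles and wild pure twistor D-modules*, Astérisque 340 (2011).

[Moc14] T. Mochizuki, *Holonomic D-modules with Betti structure*, Mém. Soc. Math. France 138–139 (2014).

[Moc18] T. Mochizuki, *Stokes shells and Fourier transforms*, arXiv:1808.01037.

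[Rou06] C. Roucairol, *Formal structure of direct image of holonomic D-modules of exponential type*, arXiv:math/0604134.

[Sab96] C. Sabbah, *On the comparison theorem for elementary irregular D-modules*, Nagoya Math. J. 141 (1996).

[Sab13] C. Sabbah, *Introduction to Stokes structures*, Lecture Notes in Math. 2060, Springer, 2013.

[Sab26] C. Sabbah, *Moderate and rapid-decay nearby cycles for holonomic D-modules*, arXiv:2608.10782.

[Tak22] K. Takeuchi, *Fourier transforms of irregular holonomic D-modules, singularities at infinity of meromorphic functions and irregular characteristic cycles*, arXiv:2211.04113.
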